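# Boolean edge CSP is tractable for all delta-matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm for Boolean constraint satisfaction when every variable occurs in two constraints and every constraint is a delta-matroid, given by its list of tuples. More generally, we solve delta-matroid parity on direct sums of arbitrary explicitly listed delta-matroids. No representability or evenness is assumed. With Feder's hardness theorem, this completes the P versus NP-complete dichotomy for Boolean CSPs with constants and two occurrences per variable.

## 1. Introduction

For Boolean vectors x and y, let Δ(x,y) be the set of coordinates where they differ. Write x+a for x with coordinate a flipped. A nonempty set D ⊆ {0,1}^X is a *delta-matroid* [1] if, for all x,y ∈ D and a ∈ Δ(x,y),

> x+a ∈ D, or x+a+b ∈ D for some b ∈ Δ(x,y) with b ≠ a.

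We call this *exchanging at a toward y*. The delta-matroid is *even* if all its tuples have the same parity.

An *instance* of Boolean edge CSP is a loopless multigraph with a constraint D_v on the half-edges at each vertex v. Loops can be removed by subdividing them with an equality constraint. A *state* x assigns a bit to every half-edge so that x_v ∈ D_v for all v. A *defect* is an edge whose halves have different values. A *solution* is a state with no defect, and a *near-solution* is a state with exactly one.

**Previous results.** Feder [5] proved the following. Suppose a Boolean constraint language Γ contains both unary constants, CSP(Γ) is NP-hard, and some relation of Γ is not a delta-matroid. Then edge CSP over Γ is NP-hard. This leaves the languages that consist of delta-matroids.

Polynomial algorithms were found for several classes of delta-matroids:

- symmetric, which is the general factor problem [2];
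- compact [8], co-independent [5] and local [3];
- zebra [6];
- linear over a common field [7].

The strongest result for listed constraints is due to Kazda, Kolmogorov and Rolínek [10]. It covers all even delta-matroids and, more generally, the "efficiently coverable" ones. Shao and Živný [14] record the conjecture that all delta-matroids are tractable. Koana and Wahlström [11], who give faster algorithms for linear delta-matroid parity, also note that this case is open.

We prove the conjecture.

**Theorem 1.** There is a deterministic polynomial-time algorithm that, given an instance whose constraints are delta-matroids presented as lists of tuples, finds a state with the minimum number of defects. In particular, it finds a solution if one exists.

The arities need not be bounded, and the exponent does not depend on the constraints. Equivalently, the theorem minimizes the number of broken pairs in delta-matroid parity on a direct sum of listed delta-matroids. Lists cannot be replaced by oracles, because matroid parity needs exponentially many oracle queries [9]. We do not optimize the exponent or treat edge weights.

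Theorem 1, Feder's theorem and Schaefer's theorem [13] give the dichotomy.

**Corollary 2.** Let Γ be a finite set of nonempty Boolean relations containing both unary constants. Edge CSP over Γ is in P if Γ is Horn, dual Horn, bijunctive or affine, or if every relation of Γ is a delta-matroid. Otherwise it is NP-complete.

**Method.** Blossom algorithms [4, 10] rely on parity: with its surroundings fixed, a subgraph that has a near-solution has no solution. For general delta-matroids this fails, and deciding whether a blossom has a solution is the original problem again.

We therefore build a *weak* algorithm (Sections 4–6). It may miss solutions, but every solution it misses has a near-solution with the same values on designated edges. In Section 3 we show that this guarantee suffices, using two nested reductions and no further recursion.

Guessing the final tuple at the one vertex that changes parity is an idea of Cornuéjols [2]. Lemma 3 is in the spirit of Lovász's structure theory of general factors [12]. The proof of Theorem 1 is self-contained.

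## 2. Walks

Projections of a delta-matroid are delta-matroids. So are the nonempty sets obtained by fixing coordinates. Neither operation lengthens the list. For sets, we abbreviate S ∪ {p} and S ∖ {p} to S+p and S−p.

A *network* is an instance that may also have *dangling* half-edges, which belong to no edge. The *boundary* of a state is its restriction to these. *Cutting* an edge makes both its halves dangling. Deleting a vertex makes the opposite halves of its edges dangling.

A *move* joins two near-solutions with the same boundary that differ in exactly two half-edges at one vertex. One of these half-edges lies in the old defect and the other in the new defect. Moves are reversible and preserve the parity of every tuple x_v.

To *walk* from a near-solution toward a state y, repeatedly exchange toward y at a half of the current defect whose value differs from y. Each step decreases the distance to y. The walk consists of moves until it ends in one of three ways:

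- **absorption:** a single flip produces a solution;
- **exit:** the second flipped half-edge is dangling, which also produces a solution;
- **agreement:** the current state agrees with y on its defect, which is then a defect of y.

A walk can also start at a solution, by exchanging at a dangling half-edge.

An instance is *covered* if, for every edge, we are given a near-solution with that edge as its defect.

**Lemma 3.** Given near-solutions x and z of a covered instance, we can find in polynomial time either a solution or a sequence of moves from x to z. In particular, in a covered instance with no solution, all near-solutions have the same parity at each vertex.

*Proof.* Stop if any walk below ends in absorption. Walk from x toward each of the given near-solutions, retracing the moves after each walk. This produces a tour x=x_0,…,x_k=x in which every edge occurs as a defect.

Walk from z toward x_0, obtaining z_0. Then walk from z_i toward x_{i+1}, obtaining z_{i+1}. The states z_i and x_i have the same defect and agree on it. So Δ(z_i,x_i) is a union of whole edges, and it excludes that defect.

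Write x_{i+1}=x_i+a+b. Then

Δ(z_{i+1},x_{i+1}) ⊆ Δ(z_i,x_i) ∪ {a,b}.

The left side excludes b, which lies in the new defect. It excludes a because the other half of the old defect is not in the right side. Thus the sets Δ(z_i,x_i) decrease, and every edge is eventually excluded. Hence z_k=x. ∎

## 3. Reduction to a weak algorithm

An edge is *free* if one of its ends has degree one and constraint {0,1}. Sections 4–6 prove the following.

**Proposition 4.** There is a polynomial-time algorithm that, given an instance and a near-solution with defect s, returns a solution or reports "stuck". If it reports "stuck", then for every solution y there is a near-solution with defect s that agrees with y on all free edges.

**Lemma 5.** Suppose we are given a state in which every defect has a half that is constant in its constraint. In polynomial time we can find either a solution, or a defect s of this state with the following property: if the instance has a solution, it has a near-solution with defect s.

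*Proof.* Choose a defect s. In every other defect, detach a constant half from its vertex and attach it to a new vertex with constraint {0,1}. Apply Proposition 4 to the resulting instance.

A returned solution gives an original state whose defects form a proper subset of the old ones, and we repeat. Suppose instead that the algorithm is stuck. An original solution gives a solution of the modified instance in which the new free edges carry the detached constants. The near-solution promised by Proposition 4 carries these constants too, so it is a near-solution of the original instance. ∎

### 3.1 Growing a set of edges

Fix a network G and a near-solution x. For an edge set U containing the defect of x, let G_U be the network obtained by cutting all other edges. Let G[U] be the instance obtained from G_U by fixing all dangling half-edges as in x.

A dangling half-edge d of G_U is an *exit of U* if G_U has a solution whose boundary differs from that of x exactly at d. Such a solution is a *witness* for d. We use one observation:

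**(E)** If G[U] has no solution and y is a solution of G, then U has an exit in Δ(x,y).

To see this, walk from x toward y until the first half-edge outside U is flipped.

Both algorithms below start with U consisting of the defect of x. For this U, solvability and exits are found by inspection. They then repeatedly add an edge e={e′,e″} such that e′ is an exit of U. Its witness x′ is a near-solution of G[U+e] with defect e. Thus G[U] remains covered.

### 3.2 Finding exits when there is no solution

**Proposition 6.** Suppose a network G has a given near-solution x with boundary ω, but no solution with boundary ω. In polynomial time we can find, for every dangling c, a solution with boundary ω+c if one exists.

*Proof.* By assumption, no G[U] has a solution. We maintain all exits of U, with witnesses. When no edge outside U contains an exit, (E) shows that we are done.

Suppose we add e. Old exits outside e remain exits. Consider a dangling half-edge d of G_{U+e} that is not an exit of U, and let u be its vertex.

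Define J like G[U+e], but project d away instead of fixing it. Then d is an exit of U+e exactly when J has a solution. Let J_0 be J with e″ held at its value in x. This instance is covered. It has no solution, since G[U] has none and d is not an exit of U. By Lemma 3,

(1) every near-solution of J_0 has the same parity at u as x′.

Here parity is computed in J, without d.

For each tuple β of J at u, restrict u to β and hold e′ at its value in x′. Skip β if these requirements conflict. Apply Lemma 5 to x′ with its tuple at u replaced by β. We claim that if J has a solution, one of these calls finds one.

Choose a solution y of J that minimizes |Δ(x′_u,y_u)|. In G_{U+e}, the walk from x′ toward y can only end by exiting at d. By minimality it ends with the tuple y_u at u. So y_u and x′_u have opposite parities in J.

The solution y agrees with x′ at e′, because J_0 has no solution. Suppose the call for β=y_u fails. Lemma 5 then guarantees a near-solution z with z_u=y_u and z_{e′}=x′_{e′}. Its defect is either e or an edge whose half at u lies in Δ(x′_u,y_u).

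In the first case z contradicts (1). In the second, walk from z toward x′ in J. The first step flips that half at u. Absorption would therefore contradict the choice of y. Agreement would give a near-solution of J_0 with the parity of y_u at u, contradicting (1). ∎

This algorithm runs in polynomial time even when its assumption fails. We always verify its outputs and discard invalid ones.

### 3.3 Finding a solution

**Proposition 7.** Given an instance G and a near-solution x, we can find a solution or decide that none exists in polynomial time.

*Proof.* Maintain U such that G[U] has no solution. Compute the exits of U by applying Proposition 6 to G_U. If there are none, G has no solution by (E).

Otherwise choose e and x′ as in Section 3.1. It suffices to solve J=G[U+e]: a solution extends to G, and if there is none we add e to U. As before, let J_0 be J with e″ held at its value in x. It is covered and has no solution.

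For each vertex u, do the following. Let R be the network obtained from J by cutting e and deleting u. Call a boundary of R *relevant* if, together with some tuple at u, it leaves at most two defects among e and the edges at u. There are polynomially many relevant boundaries.

Build a table of relevant boundaries, each with a solution of R, starting from the restriction of x′. For every entry T and dangling half-edge a, attach a to a new constant vertex that demands the opposite value. Run Proposition 6 and enter all relevant boundaries it finds. When the table stops growing, it satisfies:

(2) If T is in the table, T+a is not the boundary of a solution of R, and T+a+b is a relevant boundary of a solution, then T+a+b is in the table.

Finally, test whether some entry and some tuple at u form a solution of J.

We show that this succeeds for some u if J has a solution y. The state y agrees with x′ at e′ and differs from it at e″. Cut e and walk from y toward x′, starting at e″. This walk must end in absorption. Write it as y=y_0,…,y_k,x″, and let u be the vertex of the last flip.

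The state x″ is a near-solution of J_0, and every y_i has the opposite parity at u. By Lemma 3, x′ is joined to x″ by moves in J_0. Consider the sequence

x′, …, x″, y_k, …, y_0.

Up to x″, the *current defect* is the only defect. For y_k,…,y_1, it is the defect other than e.

Take the states of this sequence that restrict to solutions of R. Their boundaries are relevant. Two consecutive distinct boundaries have the form T and T+a+b, where a is a half of the current defect at the earlier state.

If R had a solution with boundary T+a, we could use it to remove that defect without changing the tuple at u. In the first part of the sequence this would solve J_0. In the second part it would give a near-solution of J_0 with the wrong parity at u, contrary to Lemma 3. Hence (2) applies at every step, and the boundary of y enters the table. ∎

**Proof of Theorem 1 from Proposition 4.** Start with all half-edges projected away, and restore the edges one at a time. A solution at one stage extends to a state with at most one defect at the next. So Proposition 7 finds a solution whenever one exists.

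To allow up to k defects, subdivide each edge with a vertex carrying the ternary even-parity constraint. Join its third half-edge to the input of a new vertex with k outputs. This vertex allows the zero tuple, and the tuples in which the input and exactly one output equal 1. For each j, join all the j-th outputs to a vertex that allows at most one 1.

These constraints are delta-matroids with short lists. The new instance has a solution exactly when the old one has a state with at most k defects. Try each k. ∎

## 4. Ports of a single delta-matroid

This section concerns one delta-matroid D ⊆ {0,1}^X. A port will describe how a blossom meets one vertex.

For B ⊆ X, an assignment to B is a *pattern*, and an assignment γ to X∖B is a *context*. Its *fibre* is D(γ)={p : (p,γ) ∈ D}. Two patterns are *adjacent* if they differ in one coordinate.

**Lemma 8.** Let a,b ∉ B. If D(γ) and D(γ+a+b) are nonempty and D(γ+a) is empty, then D(γ)=D(γ+a+b).

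*Proof.* Exchange at a from a tuple with context γ toward one with context γ+a+b. Since D(γ+a) is empty, the second flip must be b. For the other inclusion, exchange at b in the opposite direction. ∎

Let Φ and N be disjoint sets of patterns on B. A member of N is *active* if it is adjacent to a member of Φ. Let A be the set of members of Φ adjacent to a member of N.

A set of patterns is *regular* if it agrees with Φ on the membership of every active pattern and every pattern adjacent to an active one. In particular, it contains A. A context is regular if its fibre is.

We call (B,Φ,N) a *port* if A ≠ ∅ and the following hold.

- **(P1)** Let p ∉ N be the pattern of a tuple of D, and suppose p is adjacent to a member of N. For every ν′ ∈ N there is a ∈ Δ(p,ν′) with p+a ∈ N.
- **(P2)** Every member of N within distance one of a regular fibre is active. Consequently, regular fibres are disjoint from N.
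- **(P3)** If γ is regular, t ∉ B, and D(γ+t) is nonempty and disjoint from N, then γ+t is regular.

Fix a family of ports with disjoint coordinate sets. A tuple β *serves* port j if its pattern on B_j lies in N_j. It is *near* at j if that pattern is adjacent to a member of N_j. It is *regular* at j if its context is regular. In the last case, we may replace its pattern by any member of A_j, which makes it near at j.

A set of ports is *servable* if some tuple of D serves all of them.

### 4.1 Local walks

Suppose β′ ∈ D serves a set I of ports. Suppose β ∈ D serves all of I except possibly one port, where it is near.

While β does not serve I, use (P1) to choose a ∈ Δ(β,β′) such that the vector β+a serves I. Exchange at a toward β′. The result again fails to serve at most one port of I, and it is near there.

This *local walk through I* only flips coordinates toward β′, and it ends at a tuple serving I. **It changes at most one coordinate outside the ports of I, and only in its last step.**

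An *escape* from a regular context γ of a port is a tuple (ν,γ+b) ∈ D with ν active.

**Lemma 9.** If γ is regular and D(γ′) is nonempty but not regular, there is an escape (ν,γ+b) with b ∈ Δ(γ,γ′).

*Proof.* Suppose no context in the subcube between γ and γ′ has a fibre meeting N. Exchange repeatedly at context coordinates toward γ′. Regularity is preserved by (P3) when one context flip suffices, and by Lemma 8 otherwise. Then γ′ is regular, a contradiction.

So some tuple with context in that subcube serves the port. Walk toward it through this one port, starting from (α,γ) with α ∈ A. Since D(γ) is disjoint from N, the last step flips a context coordinate. The final pattern is adjacent to D(γ), so it is active by (P2). ∎

### 4.2 Spanning and pivoting

Say that I *spans* j ∉ I if I is servable and every tuple serving I is regular at j. Then I+j is not servable, and every servable superset of I also spans j.

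**Lemma 10.** Each of the following implies that I spans j ∉ I.

(a) There is a nonempty set C of regular contexts of j, each serving I, such that every local walk through I starting at an escape from a member of C ends with its j-context in C.

(b) I+j is not servable, and there is a tuple β serving I such that every tuple serving I and agreeing with β outside the ports of I+j is regular at j.

(c) I+j is not servable, and some superset of I spans j.

*Proof.* (a) Let β′ serve I, and choose γ ∈ C closest to its j-context. If β′ is not regular at j, take the escape given by Lemma 9 and walk toward β′. This produces a closer member of C.

(b) Let C consist of the j-contexts of the tuples described. An escape serves j, but the end of a walk through I does not. So the walk is nonempty, which means that the context coordinate flipped by the escape lies in a port of I. Moreover, the walk's only change outside the ports of I lies in B_j. Thus (a) applies.

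(c) Apply (b) to a tuple serving the superset. ∎

**Lemma 11.** Let K be a set of ports that is not servable, and let p,i ∈ K be distinct. Suppose K−i is servable, and β serves K−p and is near at p. Then there is a tuple serving K−i that

- agrees with β outside the ports of K;
- differs from β in exactly one coordinate of B_i;
- has the same fibre as β at every port outside K.

*Proof.* Walk from β through K−i. The final tuple cannot serve i, which gives the first two claims.

In each step, the vector obtained after the first flip serves K. Its fibre at any port outside K is therefore empty. Lemma 8 gives the third claim. ∎

Call I → I+p−i a *pivot* if i ∈ I, the set I spans p, and I+p−i spans i. The reverse of a pivot is a pivot. Call i *movable* in I if such a pivot exists for some p.

**Lemma 12.** Let I → I′=I+p−i be a pivot.

(a) If I spans l ≠ p, then I′ spans l.

(b) If I spans q and I+q−i is servable, then I → I+q−i is a pivot.

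(c) If S ⊇ I is servable, then S → S+p−i is a pivot.

(d) If l ∈ I−i is movable in I, then it is movable in I′.

*Proof.* (a) By Lemma 11, a tuple that serves I′ and is near at i has the same l-fibre as some tuple serving I. So it is regular at l. Every tuple serving I′ can be made near at i by changing only B_i. Hence I′+l is not servable, and Lemma 10(b) applies to any tuple that serves I′ and is near at i.

(b) Assume q ≠ p, and put I″=I+q−i. Take a tuple serving I that is near at both p and q. Lemma 11 with K=I+q gives a tuple serving I″ that is near at p.

By (a), I′+q is not servable. Lemma 11 with K=I′+q shows that every tuple serving I″ and near at p has the same i-fibre as a tuple serving I′. So it is regular at i. Since I″+i=I+q is not servable, Lemma 10(b) shows that I″ spans i.

(c) The set S spans p. Take a tuple serving S and near at p, and apply Lemma 11 with K=I+p. This shows that S+p−i is servable. It contains I′, so it spans i.

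(d) Let I → I+q−l be a pivot. If I+p−l is servable, it spans l by (b) applied to this pivot. It equals I′+i−l, so l is movable in I′.

Otherwise q ≠ p, and Lemma 10(c) shows that I−l → I′−l is a pivot. By (c), so is I+q−l → I′+q−l. By (a), I′+q−l spans l and I′ spans q. ∎

## 5. Blossoms

Fix an instance with m edges. All procedures below halt as soon as they find a solution of this instance. We omit that outcome from their statements.

### 5.1 Records

Let L be an edge set and h a near-solution with defect in L. For each vertex v meeting L, let B_v be its half-edges in L. Let Φ_v be the fibre of D_v in the context given by h. These fibres define the *home instance* on L.

A *completion* of a pattern ν on B_v is an assignment to the half-edges of L that has no defect, equals ν at v, and lies in Φ_w at every other vertex w. If a member of Φ_v has a completion, we have a solution and halt.

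Suppose z is a near-solution of the home instance, and its defect has a half a at v. Then z+a is a completion of z_v+a. We call this pattern the *repair* of z at v.

A *record* on L consists of its *home* h and the following data.

- A set W of near-solutions of the home instance. It contains h|L, is connected by moves, and has every edge of L as the defect of some member.
- For each v, a set N_v of patterns with stored completions. It contains all repairs at v of members of W. Each of its patterns is within distance one of the projection of D_v to B_v.

Define active patterns, A_v and regularity from Φ_v and N_v as in Section 4.

Every member of W has its pattern at v in A_v. Indeed, follow moves in W until the defect first meets v. Until then the pattern at v is unchanged, and at that point it is adjacent to a repair.

*Growth* means adding a new pattern, with a completion, to some N_v. A record can grow at most Σ_v (deg(v)+1)|D_v| times.

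**Lemma 13.** Let z be a solution or near-solution of an instance on L whose constraints Ψ_v are regular delta-matroids. In polynomial time we can either achieve growth, or add z to W together with a connecting sequence of moves.

*Proof.* Since A_v ⊆ Ψ_v, the set W covers this instance. Lemma 3 gives moves from h|L to z, or else a solution. If we have a solution, walking toward it from h|L gives moves followed by absorption.

Follow the sequence. Inductively, the current assignment is a near-solution of the home instance. If one of its repairs is new, we achieve growth. Otherwise both repairs are active. Regularity then excludes absorption and makes the next move valid in the home instance. ∎

A record is *saturated* if (P1) and (P2) hold at every vertex and every active pattern is a repair of a member of W. To saturate a record in polynomial time, repeat the following two tests until neither causes growth.

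1. Suppose (P1) fails for p and ν′. Write p=ν+f with ν ∈ N_v. Then f ∈ Δ(ν,ν′). Delete v from the home instance. Walk from the completion of ν toward that of ν′, starting at the half-edge opposite f. This gives a completion of p, or of p+a for some a ∈ Δ(p,ν′). Either is growth.

2. Take each regular fibre Ψ of D_v, each p ∈ Ψ, and each ν ∈ N_v within distance one of p. Replace ν by p in its completion. Apply Lemma 13 with Ψ at v and the home constraints elsewhere. Unless there is growth, the assignment lies in W and ν is its repair, so ν is active.

The second test includes Ψ=Φ_v. Thus every active pattern has a *standard completion*, obtained by repairing a member of W. Its pattern at every other vertex w lies in A_w.

**Lemma 14.** In a saturated record, let γ be a regular context at v, and let Ψ=D_v(γ+t) be disjoint from N_v. Then D_v(γ) ∪ Ψ is a regular delta-matroid. If Ψ meets A_v, then Ψ is regular.

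*Proof.* The union is obtained from D_v by fixing and projecting coordinates, so it is a delta-matroid.

Let ν be active, and suppose ν+f ∈ D_v(γ) and ν+g ∈ Ψ with f ≠ g. Neither fibre contains ν. Exchange between these two tuples, at f in one direction and at g in the other. This gives ν+g ∈ D_v(γ) and ν+f ∈ Ψ.

So Ψ contains either no pattern adjacent to ν, or exactly those in D_v(γ). This proves the first claim.

The adjacency graph between A_v and the active patterns is connected. This holds because W is connected by moves and every active pattern is a repair of a member of W. The second claim follows. ∎

A *blossom* is a saturated record satisfying (P3). It defines a port at each vertex it meets.

By Lemma 14, (P3) fails exactly when there is a *bad triple* (v,γ,t). This means that γ is regular, while D_v(γ+t) is nonempty and disjoint from N_v ∪ A_v. Bad triples can be found by scanning the lists.

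Growth enlarges N_v and A_v and can only remove regular contexts. So a blossom remains a blossom after growth and saturation. The defect of any near-solution gives a one-edge blossom, since there N_v ∪ A_v={0,1}.

A near-solution x is *L-good* if x|L ∈ W and x is regular at every port of the blossom L. Its restriction to L can then be replaced by any member of W.

Given an escape (ν,γ+b) from the context of x at a port of L, we can *leave L*. First substitute a member of W with repair ν, and then make the move to that escape. The result is a near-solution whose defect contains b.

### 5.2 Enlarging blossoms

Let x be L-good, and let L⁺ ⊇ L. A record on L⁺ with home x *extends* L if its set W⁺ contains all members of W, extended by the values of x.

Let r be the restriction of x to B_v⁺∖B_v. The definitions give:

**(X)** If ν is active for L, then (ν,r) is active for L⁺. If α ∈ A_v, then (α,r) ∈ A_v⁺. If γ is regular for L⁺, then (r,γ) is regular for L.

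**Lemma 15.** Given a near-solution x that is both L-good and L′-good, we can construct a blossom on L ∪ L′ in polynomial time.

*Proof.* Use x as home, and take the members of both sets W, extended by x. They are connected through x. Record their repairs and saturate.

Suppose (v,γ,t) is bad. Let α be the pattern of x on B_v⁺. It lies in A_v⁺, and hence in D_v(γ). Exchanging at t gives α+f ∈ D_v(γ+t) for some f. By symmetry, assume f lies in L.

The fibre for L in context (r,γ+t) is then nonempty. By (X) and Lemma 9, it is regular or contains an active pattern. By (X) again, D_v(γ+t) meets A_v⁺ ∪ N_v⁺, a contradiction. ∎

**Lemma 16.** Let z be a state with no defect outside a blossom L. If z is not regular at some port of L, we can construct a blossom on a strict superset of L in polynomial time.

*Proof.* Maintain an L-good near-solution x, initially the home. Let P be the set of edges outside L on which x and z differ. This set is nonempty, since regularity depends only on values outside L. We restart whenever we replace x, and each restart shrinks P.

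*Step 1: construct a record.* Lemma 9 gives an escape from x into an edge of P. Leave L through it, and walk toward z until the defect re-enters L. Call the result x′.

If x′ is regular at all ports of L, reset its values on L to x|L and restart with it as x. Otherwise replace z by x′. Now the walk has traversed exactly the edges of P.

The walk and the extensions of W define a record on L⁺=L ∪ P with home x. Saturate it. If it has no bad triple, we are done.

*Step 2: use a bad triple.* We show that a bad triple (v,γ,t) gives either growth of L⁺ or a restart. After growth, we saturate and look for a bad triple again. So this step proves the lemma.

Let H be the instance on L⁺ with constraint D_v(γ) ∪ D_v(γ+t) at v and the home constraints elsewhere. By Lemma 14, its constraints are regular.

In x and z, overwrite the values at v outside L⁺ by γ. The results x̃ and z̃ are states, because both patterns at v lie in A_v⁺. By (X), x̃ is regular at all ports of L. We ignore defects outside L⁺.

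Start with w=x̃ and a=t. We maintain that w is a state, is regular at all ports of L, and equals x on L. At the vertex of a, let Ψ be the fibre over the half-edges of L in the context given by w+a. If that vertex does not meet L, then Ψ ≠ ∅ simply means that w+a is a state.

- **Suppose Ψ is nonempty.** By Lemma 9, either w+a is a state, or Ψ contains an active pattern. In the latter case, substituting its standard completion on L makes w+a a state. Either way we obtain a near-solution or solution of H. Its pattern at v lies in D_v(γ+t), and hence outside A_v⁺. It cannot belong to W⁺, so Lemma 13 gives growth.

- **Suppose Ψ is empty.** Exchange at a. The first time, do so toward a tuple with context γ+t. Afterwards, do so toward z̃. There must be a second flip b, and it lies outside L. Replace w by w+a+b. Lemma 8 preserves regularity at the ports of L. If b=t, stop. Otherwise b lies in a previously unused edge of P. Let a be its other half and continue.

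Suppose we stop with b=t. Then w has context γ at v again, and it differs from x̃ on a nonempty set of whole edges of P.

Apply Lemma 13 to w|L⁺. For each pattern ν at v that is active for L, also apply it after substituting on L a member of W with repair ν. Unless there is growth, all these assignments belong to W⁺.

Let x* equal w on L⁺ and x elsewhere. It is then a near-solution. It is regular at the ports of L away from v, because w is.

If v meets L, let r be the restriction of w to B_v⁺∖B_v. For each ν as above, (ν,r) is now active for L⁺. Since γ is regular, D_v(γ) and Φ_v⁺ agree on these patterns and on all patterns adjacent to them. So x* is regular at v too.

Thus x* is L-good, and we restart with x=x*. ∎

### 5.3 Maintaining disjoint blossoms

We maintain a family of edge-disjoint blossoms. To *test* a near-solution z, proceed as follows.

1. If its defect lies in no blossom, create a one-edge blossom.
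2. If its defect lies in L and z is not regular at some port of L, enlarge L by Lemma 16.
3. Otherwise apply Lemma 13 to z|L, using the fibres at z. Either L grows and we saturate it, or z becomes L-good and *passes* the test.

An enlarged blossom L may overlap another blossom L′. In that case, take an L′-good near-solution with defect in L ∩ L′. Apply steps 2 and 3 to it and L until it is L-good. Then replace both blossoms by their union, using Lemma 15. Repeat until the family is disjoint.

Each round enlarges L, causes growth, or removes a blossom. So disjointness is restored in polynomial time.

Every failed test either causes growth or increases the quantity

2 · (number of edges in blossoms) − (number of blossoms),

which is at most 2m. Hence only polynomially many tests fail.

Each call to Lemma 13 adds polynomially many assignments to W. When a record is extended, the old copy is eventually discarded. So the stored data remain of polynomial size over polynomially many tests.

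## 6. Proof of Proposition 4

### 6.1 The algorithm

Let x be the given near-solution, with defect s. Start with no blossoms. Test every near-solution generated below, including x. Whenever a test fails, keep the updated blossoms and restart the search from x.

A blossom L is *reached* when the search generates an L-good near-solution. Let x^L be the first one. For each reached L and each vertex v meeting L, run the following *search at v*, starting from x^L.

> For a near-solution z in this search, let p be the port at v of the blossom containing its defect. For every escape from the context of z at p, leave that blossom through the escape and add the resulting near-solution to this search. Process each pair of a port and a context only once.

Each search at v has polynomial size, because its contexts come from tuples of D_v. If all searches finish without a failed test, report "stuck". The total time is polynomial.

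### 6.2 The structure of a stuck search

Let 𝒰 be the set of blossoms reached in the final run, and let L_s be the one containing s. For a generated near-solution z, let I_v(z) be the set of ports of 𝒰 at v that z_v serves.

Consider a step at v that leaves L and enters L′. Let p and i be their ports at v. An L-good state serves no port of L, and a standard completion serves exactly one.

The new state is L′-good, and the old values on L′ are obtained by repairing it at v. So the old state served exactly one port of L′, namely i. The step therefore replaces I_v by I_v+p−i and leaves every other I_w unchanged.

Consequently, within one search at v, the set K=I_v(z)+p is constant. For each port p processed in that search, let C_p be its set of processed contexts. We claim that **K−p spans p**.

Every escape from a processed context has a processed context at the port it enters. Consider a local walk through K−p that starts at such an escape and is currently at a port i ≠ p. By (P2), its next first flip produces an active pattern, which is not in the current fibre. So there is a second flip. That flip either stays in B_i and preserves the context, or produces another escape.

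The walk therefore ends with its p-context in C_p. Lemma 10(a) proves the claim.

Thus every step of the search is a pivot, and the port of L at v is spanned by I_v(x^L). By Lemma 12(a), a pivot preserves the set of ports that lie in I_v or are spanned by it. Hence I_v(x) spans every other port of 𝒰 at v.

For L ≠ L_s, consider the first step entering L on the sequence from x to x^L. Before that step, the values on L are those of x. So x serves exactly one port of L. This port is movable just before that step. By Lemma 12(d), it is also movable in the corresponding set I_v(x).

### 6.3 Imposing the values of a solution

This part is not executed by the algorithm. Let y be any solution.

A half-edge t defines a one-coordinate port with N={y_t} and Φ={1−y_t}. Call it the *pin* t. The port axioms are immediate. A servable set I spans this pin exactly when I+t is not servable.

We maintain a family 𝒰 containing L_s, a set of pins outside its blossoms, and sets I_v of ports. They satisfy the following conditions, where movability refers to the ports currently present.

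- **(C1)** Every pin at v lies in I_v. No port of L_s lies in any I_v. Every other blossom of 𝒰 has exactly one port in the sets I_v.
- **(C2)** Each I_v is servable and spans all other ports of 𝒰 at v.
- **(C3)** Every blossom port in I_v is movable.

By Section 6.2, these hold initially with no pins and I_v=I_v(x).

Let t be an unpinned half-edge outside the blossoms of 𝒰, and let v be its vertex. We show how to pin t, possibly discarding some blossoms.

**Case 1: I_v+t is servable.** Add t to I_v. Conditions (C1) and (C2) persist, and (C3) follows from Lemma 12(c).

**Case 2: I_v spans t.** Take a tuple serving I_v, and exchange at t toward y_v. There must be a second flip, in some port i ∈ I_v. This port is not a pin, since pins already agree with y.

Thus I_v+t−i is servable. By (C3) and Lemma 12(b), replacing I_v by this set is a pivot. Lemma 12(a,d) preserves (C2) and (C3). However, the blossom of i now has no port in any I_w.

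Draw an arc L → L′ if, at some vertex w, the blossom L has a port q ∉ I_w, the blossom L′ has a port l ∈ I_w, and I_w+q−l is servable. Keep only the blossoms reachable from L_s. Let I_w⁰ be I_w with the ports of discarded blossoms removed.

The blossom of i has no incoming arc and is not L_s. It is therefore discarded, which restores (C1).

Let q ∉ I_w be a port at w of a retained blossom. We claim that I_w⁰+q is not servable. Otherwise, take a tuple that serves I_w and is near at q, and walk through I_w⁰+q. At most one coordinate outside these ports changes. The result therefore serves I_w+q, or serves I_w+q−l for a discarded port l. The first contradicts (C2), and the second gives an arc to a discarded blossom. Lemma 10(c) now gives (C2) for I_w⁰.

Finally, let l ∈ I_w⁰ be a blossom port. Its blossom has an incoming arc from a retained blossom, through some port q at w. By Lemma 12(b), I_w+q−l spans l. Since I_w⁰+q is not servable, Lemma 10(c) shows that I_w⁰+q−l spans l. This gives (C3).

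Pins are never removed. So eventually every half-edge outside the remaining blossoms is pinned.

### 6.4 Assembling the near-solution

At each vertex v, choose a tuple β_v serving I_v.

Its pattern at every blossom port i ∈ I_v is active. To see this, take a pivot I_v → I_v+q−i, make β_v near at q, and apply Lemma 11. The pattern at i is then adjacent to a regular fibre, so (P2) applies.

For each remaining blossom other than L_s, take the standard completion of the pattern at its served port. For L_s, take a member of W with defect s.

These assignments prescribe a member of A at every unserved port. Substitute those patterns into the tuples β_v one at a time. By (C2), each substitution stays in D_v, and the tuple continues to serve I_v.

The result is a state whose only defect is s, and it agrees with y outside the remaining blossoms. No free edge lies in a blossom, because a repair at its free end would have given a solution. So this near-solution agrees with y on every free edge.

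This proves Proposition 4, and with it Theorem 1. ∎
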